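\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setlist{nosep}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sd}{sd}

\begin{document}
\title[Excess energy in nonconvex gradient flows]{Generic absence of excess energy for nonconvex gradient flows by submodularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider gradient flows of $\Gamma$-converging energies and ask whether well-prepared data can develop excess energy. McSwiggen and Serfaty excluded this by convexity for hypersingular particles on the line, and asked for a criterion in the nonconvex case, whose model example is the Allen--Cahn equation. We give one, based on submodularity. We prove that in every dimension, and past all singularities, the Allen--Cahn energy converges at almost every time to the perimeter of the limiting mean curvature flow, for all but countably many initial interfaces in any smooth foliation. The limit thus has multiplicity one at almost every time. The same holds for the minimizing movement and thresholding schemes, which establishes for generic data the energy convergence hypothesis of Luckhaus and Sturzenhecker. The proof rests on a monotonicity formula in which the dissipation is split according to the sign of the velocity, and uses no regularity theory for the limiting flow.
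\end{abstract}

\maketitle

\section{Introduction}
\subsection{Setting of the problem}
We study solutions $u_\ep:[0,\infty)\times\R^d\to[0,1]$, $d\ge2$, of the Allen--Cahn equation
\begin{equation}\label{AC}
\partial_tu_\ep=\Delta u_\ep-\frac1{\ep^2}W'(u_\ep),\qquad W(u)=18u^2(1-u)^2 .
\end{equation}
It decreases the energy
\begin{equation}\label{energy}
E_\ep(u)=\int_{\R^d}e_\ep(u)\,dx,\qquad e_\ep(u)=\frac\ep2|\nabla u|^2+\frac1\ep W(u),
\end{equation}
which $\Gamma$-converges to the perimeter $P$ as $\ep\to0$. If $u_\ep(t)\to\one_{\Omega(t)}$, then $\liminf E_\ep(u_\ep(t))\ge P(\Omega(t))$. The difference between the two sides is the \emph{excess energy}. It accounts for interfaces which lie on top of one another and cannot be seen in $\Omega(t)$. The problem is to decide whether it can appear if it is absent at time $0$.

This is a basic difficulty in the $\Gamma$-convergence of gradient flows \cite{SS,Ser}. McSwiggen and Serfaty \cite{MS} recently derived the porous medium equation from hypersingular Riesz particles on the line, and the heart of their proof is that convexity forbids excess energy. They point to \eqref{AC} as the standard example where convexity fails, and ask which criteria exclude excess energy for nonconvex energies.

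For \eqref{AC} the question goes back to Ilmanen \cite{Il}. He proved that the measures $e_\ep(u_\ep)\,dx$ converge to a Brakke flow, and Tonegawa \cite{To} showed that its multiplicity is an integer. Higher multiplicities do occur for ill-prepared data \cite{BrS}. For well-prepared data they are absent as long as the limit is smooth, see for instance \cite{FLS}. Beyond that time, it is customary to \emph{assume} that
\begin{equation}\label{LS}
\lim_{\ep\to0}\int_0^TE_\ep(u_\ep(t))\,dt=\int_0^TP(\Omega(t))\,dt .
\end{equation}
Luckhaus and Sturzenhecker \cite{LS} introduced this hypothesis in 1995 for the minimizing movement scheme. It is also the hypothesis of the convergence theorems of Laux and Otto \cite{LO} for thresholding and of Laux and Simon \cite{LSi} for the Allen--Cahn equation.

We prove \eqref{LS} for generic initial interfaces, in all dimensions, for all times and for all three approximations.

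\subsection{Gradient flow aspect}
Equation \eqref{AC} is the gradient flow of $E_\ep$ for the inner product of $L^2(\ep\,dx)$. The property that replaces convexity is \emph{submodularity}:
\begin{equation}\label{sub}
E(u\wedge v)+E(u\vee v)\le E(u)+E(v),
\end{equation}
where $\wedge$ and $\vee$ are the pointwise minimum and maximum. The energies $E_\ep$ satisfy \eqref{sub}, as do the perimeter and the particle energies of \cite{MS}.

It is classical that \eqref{sub} gives a comparison principle. We show that it also gives a monotonicity formula. If $u\le v$ are two trajectories of the gradient flow of $E$, then
\begin{equation}\label{mono}
t\longmapsto\inf_{u(t)\le z\le v(t)}E(z)+\int_0^t\|\dot u_-\|^2+\int_0^t\|\dot v_+\|^2\quad\text{is nondecreasing}.
\end{equation}
Here $f_\pm$ are the positive and negative parts of $f$. In words, the least energy between two solutions drops only when the lower one moves down or the upper one moves up, and the drop is paid for by that part of the dissipation. No constant depending on $E$ appears, so \eqref{mono} is insensitive to the loss of semiconvexity as $\ep\to0$.

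\subsection{The scheme}
To exclude excess energy, we show that the flow dissipates at least the perimeter lost by its limit. We embed the solution in an increasing family indexed by a level $c$, and split the dissipation of each member into an upward part $D^+$ and a downward part $D^-$. There are three steps.
\begin{enumerate}
\item By \eqref{mono}, $D^+$ is nondecreasing in $c$ and $D^-$ is nonincreasing, up to Lipschitz errors. Their variation in $c$ controls the perimeter that can be saved by moving an interface between nearby levels.
\item On a short time interval, we bound $D^+$ and $D^-$ from below by means of obstacle problems that involve only the limiting flow. The two bounds add up to the loss of perimeter, minus a defect. By the first step, the defects at dyadic scales are summable. This gives the result for almost every level.
\item Monotonicity in $c$ extends the result to all levels but countably many.
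\end{enumerate}

\subsection{Statement of the main result}
Let $\phi_0\in C^2(\R^d)$ be equal to a constant $\phi_\infty$ outside an open ball $B_R$. Let $\phi$ be the viscosity solution of the level set equation for mean curvature flow,
\begin{equation}\label{LSF}
\partial_t\phi=|\nabla\phi|\,\dv\frac{\nabla\phi}{|\nabla\phi|},\qquad\phi(0)=\phi_0,
\end{equation}
and set
\[
\Omega_c(t):=\{x:\phi(t,x)<c\},\qquad p(c,t):=P(\Omega_c(t)).
\]
Given a regular value $c<\phi_\infty$ of $\phi_0$, we assume of the initial data:
\begin{itemize}[leftmargin=3.4em]
\item[(H1)] \emph{convergence}: $u_\ep(0)\in H^1(\R^d)$ has values in $[0,1]$, and for every $\eta>0$ it converges to $\one_{\Omega_c(0)}$ uniformly on $\{|\phi_0-c|\ge\eta\}$;
\item[(H2)] \emph{well-preparedness}: $E_\ep(u_\ep(0))\to P(\Omega_c(0))$.
\end{itemize}

\begin{theo}\label{thm:main}
Let $d\ge2$. There is a countable set $S\subset\R$, depending only on $\phi_0$, with the following property. Let $c<\phi_\infty$ be a regular value of $\phi_0$ outside $S$, and let $u_\ep$ be any solutions of \eqref{AC} satisfying \textup{(H1)--(H2)}. Then for almost every $t>0$, as $\ep\to0$,
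\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item (convergence of the phases) $u_\ep(t)\to\one_{\Omega_c(t)}$ in $L^1_\loc(\R^d)$;
\item (convergence of the energy) $E_\ep(u_\ep(t))\to P(\Omega_c(t))$, and $e_\ep(u_\ep(t))\,dx$ converges narrowly to the measure $\mathcal H^{d-1}$ restricted to the reduced boundary $\partial^*\Omega_c(t)$;
\item (convergence of the dissipation) the two integrals $\int_0^t\int_{\R^d}\ep(\partial_tu_\ep)_\pm^2$ have limits which do not depend on the choice of $u_\ep$, and whose sum is $P(\Omega_c(0))-P(\Omega_c(t))$.
\end{enumerate}
In particular \eqref{LS} holds for every $T$. Moreover, $\limsup_\ep E_\ep(u_\ep(t))\le P(\Omega_c(t))$ for all $t$ outside a countable set.
\end{theo}

No subsequence is extracted, and nothing is assumed about the singularities of the flow. Item (i) is known \cite{ESS,BS}; items (ii) and (iii) are new. Taking for $\phi_0$ a truncated signed distance, we see that the theorem applies to all but countably many of the nearby parallel hypersurfaces of any closed embedded $C^2$ hypersurface. When the members of the foliation are related by a symmetry, there is no exception.

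\begin{coro}\label{coro:star}
The conclusions of Theorem~\ref{thm:main} hold for every bounded $C^2$ initial domain which is strictly star-shaped.
\end{coro}

In general some levels must be excluded, because smooth surfaces can fatten \cite{IW}, and (i) then fails for suitable data. We do not know whether excess energy can form at the exceptional levels. Nor do we prove the multiplicity one conjecture for tangent flows, which concerns every point of space-time.

\subsection{Other related works}
The closest result is that of Evans and Spruck \cite{ES4}. They proved that almost every level set of $\phi$ is a Brakke flow of unit density, and Ullrich and Laux \cite{UL} showed that it is a distributional solution. These theorems concern $\phi$ and a particular regularization of \eqref{LSF}. They leave open, for instance, that the Allen--Cahn energy covers the same interface three times. Their main tool is an $L^1$ bound on the curvature of the level sets, and our estimate \eqref{gbound} is a variational counterpart of that bound.

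For mean convex initial sets, \eqref{LS} was proved by De Philippis and Laux \cite{DL} for minimizing movements, and by Fuchs and Laux \cite{FL} for thresholding. They use one-sided minimality, which is also central in White's regularity theory \cite{Wh}; see also \cite{MeS}. Our obstacle problems are inspired by this idea, but the velocity may here change sign. The one-step estimate behind \eqref{mono} is akin to the Lewy--Stampacchia inequality, whose link with submodularity is explained in \cite{GM}.

For surfaces in $\R^3$, Bamler and Kleiner \cite{BK} proved the multiplicity one conjecture, and the singularities of generic flows are understood \cite{CCMS,BK}. We use none of this theory. Finally, for convex energies on a Hilbert space, the convergence of the energies along the flow is classical \cite{At}.

\subsection{Generalizations}
\subsubsection{Time-discrete schemes}
Theorem~\ref{thm:main} is deduced from a general criterion, Theorem~\ref{thm:crit}. The criterion also covers the minimizing movement scheme \cite{ATW,LS} and the thresholding scheme \cite{MBO}, with the same exceptional set. This is Theorem~\ref{thm:discrete}.

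\subsubsection{Other energies}
For the particles of \cite{MS}, formula \eqref{mono} gives an exact Lyapunov functional which measures excess energy. It persists when a periodic substrate destroys convexity (Corollary~\ref{coro:part}). On the other hand, the method needs an order-preserving flow. It does not apply to the Cahn--Hilliard equation, to multiphase systems, or to Riesz particles in dimension $d\ge2$.

\subsection{Plan of the paper}
Section~\ref{sec:limit} recalls the results we use about the limiting flow. Section~\ref{sec:mono} proves the monotonicity formula. Section~\ref{sec:proof} states and proves the criterion, then applies it to \eqref{AC}. Section~\ref{sec:discrete} treats the two time-discrete schemes.

\section{The limiting flow}\label{sec:limit}
\subsection{The facts we shall use}
Inclusions between sets are understood up to null sets, and $\sd_Z$ is the signed distance to $\partial Z$, negative in $Z$.

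\begin{prop}\label{prop:facts}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item\label{f:phi} The function $\phi$ is continuous and equals $\phi_\infty$ outside $B_R$. There is $L>0$ such that $|\phi(t,x)-\phi(s,x)|\le L|t-s|$. The sets $\{\phi<c\}$ and $\{\phi>c\}$ are determined by $\{\phi_0<c\}$ and $\{\phi_0>c\}$.
\item\label{f:per} The perimeter is lower semicontinuous in $L^1_\loc$, sequences of bounded perimeter are relatively compact in $L^1_\loc$, and $P(A\cap B)+P(A\cup B)\le P(A)+P(B)$. Every bounded set of finite perimeter can be approximated, in $L^1$ and in perimeter, by smooth superlevel sets of its mollifications.
\item\label{f:MM} If $E_\ep(z_\ep)$ is bounded, a subsequence of $z_\ep$ converges in $L^1_\loc$ to some $\one_Z$, and along it $P(Z;U)\le\liminf\int_Ue_\ep(z_\ep)$ for every open set $U$. There are nonincreasing Lipschitz functions $q_\ep$, equal to $1$ on $(-\infty,-\sqrt\ep]$ and to $0$ on $[\sqrt\ep,\infty)$, such that $E_\ep(q_\ep(\sd_Z))\to P(Z)$ for every bounded $C^2$ open set $Z$.
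\item\label{f:ESS} Under \textup{(H1)}, the solution of \eqref{AC} converges locally uniformly to $1$ in $\{t>0,\ \phi<c\}$ and to $0$ in $\{t>0,\ \phi>c\}$.
\end{enumerate}
\end{prop}

Item \ref{f:phi} is in \cite{CGG,ES1}, the bound in time coming from comparison with $\phi_0\pm Lt$. For \ref{f:per} see \cite{Mag}, and for \ref{f:MM} see \cite{Mod}.

Item \ref{f:ESS} is proved in \cite{BSS,BS}, following \cite{ESS}, for a fixed uniformly continuous datum $g$ with $\{g>\frac12\}=\{\phi_0<c\}$ and $\{g<\frac12\}=\{\phi_0>c\}$. The general case follows by comparison. Indeed, under (H1) and for small $\ep$, $u_\ep(0)$ lies below
\[
g=\min\Big(1,\max\Big(\frac14,\frac12+\frac{c+2\eta-\phi_0}{2\eta}\Big)\Big),
\]
which is such a datum for the level $c+2\eta$. The lower bound is symmetric.

\subsection{Calibration of the initial data}
From now on, $I=(\alpha,\beta)$ is a bounded interval whose closure consists of regular values of $\phi_0$ smaller than $\phi_\infty$. Countably many such intervals cover all these regular values.

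\begin{lem}\label{lem:calib}
There is $K>0$ such that, for $a\le c\le b$ in $I$, we have $p(c,0)\le K$ and
\[
P(Z)\ge p(c,0)-K(b-a)\qquad\text{whenever }\Omega_a(0)\subset Z\subset\Omega_b(0).
\]
\end{lem}
\begin{proof}
Let $\xi\in C^1_c(\R^d;\R^d)$ satisfy $|\xi|\le1$, and $\xi=\nabla\phi_0/|\nabla\phi_0|$ on the compact set $\phi_0^{-1}(\bar I)$. Then $p(c,0)=\int_{\Omega_c(0)}\dv\xi$ is bounded, and
\[
P(Z)\ge\int_Z\dv\xi\ge p(c,0)-\|\dv\xi\|_\infty|\Omega_b(0)\setminus\Omega_a(0)|.
\]
The last volume is $O(b-a)$ by the coarea formula.
\end{proof}

\section{Monotonicity results}\label{sec:mono}
Let $\X$ be a lattice of functions, that is, a set stable under $\wedge$ and $\vee$, and let $E:\X\to[0,\infty)$. For $u\le v$ in $\X$, set
\[
M(u,v):=\inf\{E(z):z\in\X,\ u\le z\le v\}.
\]
We write $[D]_t^s:=D(s)-D(t)$.

\begin{defi}\label{def:split}
A \emph{splitting} of a curve $u:[0,\infty)\to\X$ is a pair of nondecreasing functions $D^\pm_u$, vanishing at $0$, with the following two properties. First,
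\[
D_u^+(t)+D_u^-(t)=E(u(0))-E(u(t)).
\]
Second, for all $0\le t<s$ and $\eta>0$ there are times $t=t_0<\dots<t_n=s$ such that, for all $z\in\X$,
\begin{align}
z\le u(s)&\ \Longrightarrow\ E\big(z\wedge u(t_0)\wedge\dots\wedge u(t_n)\big)\le E(z)+[D_u^+]_t^s+\eta,\label{drag+}\\
z\ge u(s)&\ \Longrightarrow\ E\big(z\vee u(t_0)\vee\dots\vee u(t_n)\big)\le E(z)+[D_u^-]_t^s+\eta.\label{drag-}
\end{align}
\end{defi}

Thus a competitor lying below the curve can be carried backward in time, staying below the curve, at the price of $D^+$ alone.

Suppose now that $\X$ is contained in a space $H=L^2(\mu)$, and that $E$ satisfies \eqref{sub} and is lower semicontinuous on $\X$ for the norm of $H$. We call \emph{trajectory} an $\X$-valued curve $u\in C([0,\infty);H)\cap C^1((0,\infty);H)$ such that, for some $\Lambda\ge0$ and all $t>0$, $y\in\X$,
\begin{gather}
E(y)\ge E(u(t))-\langle\dot u(t),y-u(t)\rangle-\Lambda\|y-u(t)\|^2,\label{subdiff}\\
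E(u(0))-E(u(t))=\int_0^t\|\dot u\|^2.\label{EDE}
\end{gather}

\begin{prop}[Monotonicity formula]\label{prop:mono}
For every trajectory $u$, the functions $D^\pm_u(t)=\int_0^t\|\dot u_\pm\|^2$ form a splitting. If $u,v$ are trajectories with $u(0)\le v(0)$, then $u\le v$ at all times, and for $0\le t<s$,
\begin{equation}\label{key}
M(u(t),v(t))\le M(u(s),v(s))+[D_u^-]_t^s+[D_v^+]_t^s .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: Order.} Let $w=(u-v)_+$. Apply \eqref{subdiff} to $u$ with $y=u\wedge v=u-w$, and to $v$ with $y=u\vee v=v+w$. Adding and using \eqref{sub} gives $\langle\dot u-\dot v,w\rangle\le2\Lambda\|w\|^2$. Hence $w=0$ by Gronwall's lemma.

\emph{Step 2: One time step.} Consider a partition $t=t_0<\dots<t_n=s$, and write $u_k=u(t_k)$. Set
\begin{align*}
d_k^+(u)&:=\sup\{E(z\wedge u_k)-E(z):z\in\X,\ z\le u_k\vee u_{k+1}\},\\
d_k^-(u)&:=\sup\{E(z\vee u_k)-E(z):z\in\X,\ z\ge u_k\wedge u_{k+1}\}.
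\end{align*}
If $z\le u_k\vee u_{k+1}$, then $0\le z\vee u_k-u_k\le(u_{k+1}-u_k)_+$. By \eqref{sub},
\[
E(z\wedge u_k)-E(z)\le E(u_k)-E(z\vee u_k).
\]
For $t_k>0$ we bound the right-hand side by \eqref{subdiff}. Arguing symmetrically for $d_k^-$, we obtain
\[
d_k^\pm(u)\le\big\langle\dot u(t_k)_\pm,(u_{k+1}-u_k)_\pm\big\rangle+\Lambda\|u_{k+1}-u_k\|^2 .
\]
If $t>0$, then $\dot u$ is uniformly continuous on $[t,s]$. The sum over $k$ of these upper bounds therefore tends to $[D_u^\pm]_t^s$ as the mesh tends to $0$.

If $t=0$, we use for the first step the bound
\[
d_0^\pm(u)\le E(u_0)-\inf\{E(y):y\in\X,\ \|y-u_0\|\le\|u_1-u_0\|\},
\]
which tends to $0$ with $t_1$ by lower semicontinuity. We choose $t_1$ small, and then a fine partition of $[t_1,s]$. In both cases, given two trajectories and $\eta>0$, there is a single partition for which
\begin{equation}\label{sumd}
\sum_kd_k^\pm(u)\le[D_u^\pm]_t^s+\eta,\qquad\sum_kd_k^\pm(v)\le[D_v^\pm]_t^s+\eta .
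\end{equation}

\emph{Step 3: Going backward in time.} If $z\le u(s)$, set $z_n=z$ and $z_k=z_{k+1}\wedge u_k$. Then $z_{k+1}\le u_{k+1}$, so $E(z_k)\le E(z_{k+1})+d_k^+(u)$. Summing proves \eqref{drag+}. The proof of \eqref{drag-} is symmetric, and \eqref{EDE} shows that $D^\pm_u$ is a splitting.

If $u(s)\le z\le v(s)$, set $z_n=z$ and
\begin{equation}\label{recur}
y_k=z_{k+1}\wedge v_k,\qquad z_k=y_k\vee u_k .
\end{equation}
Then $u_k\le z_k\le v_k$ for all $k$. Since $z_{k+1}\le v_{k+1}$ and $y_k\ge u_{k+1}\wedge u_k$, we have
\[
E(z_k)\le E(y_k)+d_k^-(u)\le E(z_{k+1})+d_k^+(v)+d_k^-(u).
\]
Summing and using \eqref{sumd} proves \eqref{key}.
\end{proof}

As a first application, let $\X=\{x_1<\dots<x_N\}\subset\R^N$, and let
\[
E(\mathbf x)=c_N\sum_{i<j}(x_j-x_i)^{-\mathsf s}+\frac1N\sum_iU(Nx_i),
\]
where $c_N,\mathsf s>0$ and $U\in C^2(\R)$ is nonnegative and $1$-periodic. The Riesz energy of \cite{MS} is the case $U=0$. In general, the Hessian of $E$ has large negative eigenvalues.

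\begin{coro}\label{coro:part}
For every positive $\delta\in\frac1N\mathbb Z$, the quantity
\[
E(\mathbf x)-\inf\{E(\mathbf y):\mathbf y\in\X,\ \max_i|y_i-x_i|\le\delta\}
\]
is nonincreasing along the gradient flow of $E$.
\end{coro}
\begin{proof}
A convex function of $x_j-x_i$ is submodular, and so is any function of a single coordinate. Hence \eqref{sub} holds, and $E$ is semiconvex for fixed $N$. The translates $\mathbf x(t)\pm\delta$ are trajectories with the same $D^\pm$ as $\mathbf x(t)$. For this pair, the last two terms of \eqref{key} add up to $E(\mathbf x(t))-E(\mathbf x(s))$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\subsection{A general criterion}
An \emph{admissible family} on $I$ consists of a sequence $\ep\to0$ and, for each $\ep$, of:
\begin{itemize}
\item a lattice $\X_\ep$ of measurable functions from $\R^d$ to $[0,1]$ or to $[0,1]^2$;
\item an energy $E_\ep:\X_\ep\to[0,\infty)$, not necessarily \eqref{energy};
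\item curves $u_\ep^c:[0,\infty)\to\X_\ep$, for $c\in I$, with splittings $D^\pm_{\ep,c}$.
\end{itemize}
For values in $[0,1]^2$, which are needed only for thresholding, order and convergence refer to both components. We write
\[
E^c_\ep(t):=E_\ep(u^c_\ep(t)),\qquad M_\ep^{a,b}(t):=M(u_\ep^a(t),u_\ep^b(t)),
\]
and require the following.
\begin{itemize}[leftmargin=3.4em]
\item[(A1)] \emph{Compactness and $\Gamma$-liminf.} Along any subsequence of the $\ep$'s, a sequence $z_\ep\in\X_\ep$ of bounded energy has a further subsequence converging in $L^1_\loc$ to some $\one_Z$, along which $P(Z)\le\liminf E_\ep(z_\ep)$.
\item[(A2)] \emph{Convergence.} For each $c\in I$, $u^c_\ep(0)\to\one_{\Omega_c(0)}$ in $L^1_\loc$ and $E^c_\ep(0)\to p(c,0)$. Moreover, $u^c_\ep$ converges locally uniformly to $1$ in $\{t>0,\ \phi<c\}$ and to $0$ in $\{t>0,\ \phi>c\}$.
\item[(A3)] \emph{$\Gamma$-limsup between obstacles.} Let $t>0$, let $a<a'<b'<b$ be in $I$, and let $Z$ have finite perimeter with $\Omega_{a'}(t)\subset Z\subset\Omega_{b'}(t)$. Then there are $z_\ep\in\X_\ep$ such that $z_\ep\to\one_Z$ in $L^1_\loc$, $\limsup E_\ep(z_\ep)\le P(Z)$, and $u^a_\ep(t)\le z_\ep\le u^b_\ep(t)$ for small $\ep$.
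\item[(A4)] \emph{Monotonicity.} Let $t>0$ and $a<b$ in $I$. For small $\ep$, we have $u^a_\ep\le u^b_\ep$ on $[0,t]$ and
\[
M_\ep^{a,b}(0)\le M_\ep^{a,b}(t)+D^-_{\ep,a}(t)+D^+_{\ep,b}(t).
\]
\end{itemize}

\begin{theo}\label{thm:crit}
There are a countable set $S_I\subset I$ and functions $\D_c^\pm(t)$, depending only on $\phi$ and $I$, such that for every admissible family and every $c\in I\setminus S_I$:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item $\limsup_\ep E^c_\ep(t)\le p(c,t)$ for all $t$ outside a countable set;
\item for almost every $t$, we have $u^c_\ep(t)\to\one_{\Omega_c(t)}$ in $L^1_\loc$, $E^c_\ep(t)\to p(c,t)$ and $D^\pm_{\ep,c}(t)\to\D^\pm_c(t)$.
\end{enumerate}
The exceptional times do not depend on the family.
\end{theo}

The proof occupies Sections~\ref{sec:compare}--\ref{sec:concl}. We may assume that an admissible family exists. By (A2),
\begin{equation}\label{balance}
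E^c_\ep(t)=p(c,0)-D^+_{\ep,c}(t)-D^-_{\ep,c}(t)+o(1).
\end{equation}
By (A1) and (A2), if $|\{\phi(t)=c\}|=0$, then
\begin{equation}\label{liminf}
u^c_\ep(t)\to\one_{\Omega_c(t)}\ \text{ in }L^1_\loc\qquad\text{and}\qquad p(c,t)\le\liminf_\ep E^c_\ep(t)\le K .
\end{equation}
For fixed $t$, this applies to all but countably many $c$. Since $\Omega_{c'}(t)\uparrow\Omega_c(t)$ as $c'\uparrow c$, it follows that $p\le K$ on all of $I\times[0,\infty)$.

\subsection{Comparing the dissipations of different levels}\label{sec:compare}
\begin{lem}\label{lem:compare}
For every admissible family, every $t>0$ and all $a\le c\le b$ in $I$ with $a<b$,
\begin{equation}\label{star}
p(c,0)-K(b-a)\le M_\ep^{a,b}(t)+D^-_{\ep,a}(t)+D^+_{\ep,b}(t)+o(1).
\end{equation}
In particular,
\begin{align}
0\le E^a_\ep(t)-M_\ep^{a,b}(t)&\le D^+_{\ep,b}(t)-D^+_{\ep,a}(t)+K(b-a)+o(1),\label{comp+}\\
0\le E^b_\ep(t)-M_\ep^{a,b}(t)&\le D^-_{\ep,a}(t)-D^-_{\ep,b}(t)+K(b-a)+o(1).\label{comp-}
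\end{align}
\end{lem}
\begin{proof}
By (A1) and (A2), almost minimizers for $M_\ep^{a,b}(0)$ converge along subsequences to sets lying between $\Omega_a(0)$ and $\Omega_b(0)$. Lemma~\ref{lem:calib} then gives $\liminf M_\ep^{a,b}(0)\ge p(c,0)-K(b-a)$, and \eqref{star} follows from (A4). Taking $c=a$ or $c=b$ and using \eqref{balance} gives the upper bounds in \eqref{comp+} and \eqref{comp-}. The lower bounds hold because $u^a_\ep(t)$ and $u^b_\ep(t)$ are competitors for $M^{a,b}_\ep(t)$.
\end{proof}

We now define
\begin{equation}\label{defD}
\D^\pm_c(t):=\inf\ \liminf_{\ep\to0}D^\pm_{\ep,c}(t),
\end{equation}
the infimum being over all admissible families on $I$. These functions have values in $[0,K]$ and are nondecreasing in $t$. By Lemma~\ref{lem:compare},
\begin{equation}\label{monoD}
\D^+_c(t)+Kc\ \text{ is nondecreasing in }c,\qquad\D^-_c(t)-Kc\ \text{ is nonincreasing in }c .
\end{equation}

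\subsection{Obstacle problems for the limiting flow}\label{sec:obstacle}
For $A\subset B$, let
\[
\M(A,B):=\inf\{P(Z):A\subset Z\subset B\}.
\]
If $A\subset B\subset C$ and $A\subset Z\subset C$, then $Z\cap B$ and $Z\cup B$ are competitors for $\M(A,B)$ and $\M(B,C)$. By submodularity,
\begin{equation}\label{subM}
\M(A,B)+\M(B,C)\le P(B)+\M(A,C).
\end{equation}

The functions of $(c,t)$ integrated below are measurable. Indeed, $p$ is a countable supremum of Borel functions. By compactness, $\M(\Omega_a(t),\{\phi(s)\le b\})$ is lower semicontinuous in $(a,b,t,s)$, and it equals $\M(\Omega_a(t),\Omega_b(s))$ whenever $|\{\phi(s)=b\}|=0$.

Call $(c,t)\in I\times(0,\infty)$ \emph{good} if $|\{\phi(t)=c\}|=0$ and $c$ is a Lebesgue point of $p(\cdot,t)$. For each $t>0$, almost every $c$ gives a good pair.

\begin{lem}\label{lem:recovery}
If $a<b$ and the pairs $(a,t)$, $(b,t)$ are good, then the conclusion of \textup{(A3)} holds for every $Z$ of finite perimeter with $\Omega_a(t)\subset Z\subset\Omega_b(t)$.
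\end{lem}
\begin{proof}
We omit $t$. Choose $a_n\downarrow a$ and $b_n\uparrow b$ such that $p(a_n)\to p(a)$ and $p(b_n)\to p(b)$. Let $Y_n=Z\cup\Omega_{a_n}$ and $Z_n=Y_n\cap\Omega_{b_n}$. Applying submodularity twice,
\[
P(Z_n)\le P(Z)+\big[p(a_n)-P(Z\cap\Omega_{a_n})\big]+\big[p(b_n)-P(Y_n\cup\Omega_{b_n})\big].
\]
In $L^1$ we have $Z\cap\Omega_{a_n}\to\Omega_a$, $Y_n\cup\Omega_{b_n}\to\Omega_b$ and $Z_n\to Z$. By lower semicontinuity, each bracket has nonpositive upper limit. Since (A3) applies to $Z_n$ for large $n$, a diagonal argument concludes.
\end{proof}

In the rest of this subsection we use the convention that $\Omega_c(t)=\emptyset$ for $c\le\alpha$ and $\Omega_c(t)=\R^d$ for $c\ge\beta$, so that $p(c,t)=0$ for $c\notin I$. For $\delta>0$, the defect in \eqref{subM} for three equally spaced levels at time $t$ is
\begin{equation}\label{defR}
R_\delta(c,t):=p(c,t)+\M(\Omega_{c-\delta},\Omega_{c+\delta})-\M(\Omega_{c-\delta},\Omega_c)-\M(\Omega_c,\Omega_{c+\delta})\ \ge0 .
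\end{equation}
Set $\tau_n=2^{-n}$ and $\delta_n=2L\tau_n$.

\begin{lem}\label{lem:defect}
For almost every $c\in I$ and every $T>0$,
\[
\lim_{n\to\infty}\frac1{\tau_n}\int_0^TR_{\delta_n}(c,t)\,dt=0 .
\]
\end{lem}
\begin{proof}
Fix $t>0$ and let $\gamma_\delta(c):=p(c,t)-\M(\Omega_c(t),\Omega_{c+\delta}(t))$. This function has values in $[0,K]$ and vanishes outside $I$. We claim that
\begin{equation}\label{gbound}
g(\delta):=\frac1\delta\int_\R\gamma_\delta(c)\,dc\le K_1:=K(2+|I|).
\end{equation}
For almost every $c$, the points $c_0<\dots<c_m$ of $(c+\delta\mathbb Z)\cap I$ all give good pairs $(c_j,t)$. Take any admissible family. By \eqref{liminf} and Lemma~\ref{lem:recovery}, for $j<m$,
\[
\gamma_\delta(c_j)\le\liminf_\ep\big(E_\ep^{c_j}(t)-M_\ep^{c_j,c_{j+1}}(t)\big).
\]
We sum \eqref{comp+} over $j<m$. The dissipations telescope, so that $\sum_{j<m}\gamma_\delta(c_j)\le K+K|I|$. The remaining term $\gamma_\delta(c_m)$ is at most $K$. Averaging over $c\in(0,\delta)$ gives \eqref{gbound}.

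Next, $R_\delta(c,t)=\gamma_\delta(c-\delta)+\gamma_\delta(c)-\gamma_{2\delta}(c-\delta)$, and hence
\[
\frac1{2\delta}\int_\R R_\delta(c,t)\,dc=g(\delta)-g(2\delta).
\]
This telescopes along the sequence $\delta_n$. Using \eqref{gbound} and integrating in time,
\[
\sum_{n\ge1}\frac1{2\delta_n}\int_0^T\!\!\int_\R R_{\delta_n}(c,t)\,dc\,dt\le K_1T .
\]
All terms are nonnegative. So for almost every $c$ and every integer $T$, the series $\sum_n\delta_n^{-1}\int_0^TR_{\delta_n}(c,t)\,dt$ converges, and its terms tend to $0$.
\end{proof}

\subsection{The dissipation inequality}\label{sec:dissip}
\begin{prop}\label{prop:dissip}
For almost every $c\in I$, the following holds for almost every $T>0$: for every admissible family,
\[
D^\pm_{\ep,c}(T)\longrightarrow\D^\pm_c(T).
\]
The exceptional values of $c$ and $T$ do not depend on the family.
\end{prop}

\begin{proof}
\emph{Step 1: Freezing one obstacle.} Let $\tau>0$ and $\delta=2L\tau$, and suppose that $[c-3\delta,c+3\delta]\subset I$. Let $t>0$ and $s=t+\tau$ be such that $(c,t)$ and $(c,s)$ are good. Set
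\[
A=\Omega_{c-\delta}(t),\qquad B=\Omega_c(t),\qquad B'=\Omega_c(s),\qquad C=\Omega_{c+\delta}(t).
\]
By Proposition~\ref{prop:facts}\ref{f:phi}, for all $r\in[t,s]$,
\begin{equation}\label{sep}
\phi(r)\le c-\tfrac\delta2\ \text{ on }\bar A,\qquad\phi(r)\ge c+\tfrac\delta2\ \text{ outside }C,
\end{equation}
and also $\Omega_{c-2\delta}(s)\subset A\subset B'\subset C\subset\Omega_{c+2\delta}(s)$. We claim that for every admissible family,
\begin{align}
\liminf_\ep\,[D^+_{\ep,c}]_t^s&\ge\ell^+_\tau(c,t):=\M(A,B)-\M(A,B'),\label{l+}\\
\liminf_\ep\,[D^-_{\ep,c}]_t^s&\ge\ell^-_\tau(c,t):=\M(B,C)-\M(B',C).\label{l-}
\end{align}

Let $Z$ have finite perimeter, with $A\subset Z\subset B'$. Choose $a\in(c-3\delta,c-2\delta)$ such that $(a,s)$ is good. Lemma~\ref{lem:recovery}, applied at time $s$ to the levels $a$ and $c$, provides $z_\ep\le u^c_\ep(s)$ with $z_\ep\to\one_Z$ and $\limsup E_\ep(z_\ep)\le P(Z)$. By \eqref{drag+}, there are times $t=t_0<\dots<t_n=s$, depending on $\ep$, such that
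\[
\tilde z_\ep:=z_\ep\wedge u^c_\ep(t_0)\wedge\dots\wedge u^c_\ep(t_n)\qquad\text{satisfies}\qquad E_\ep(\tilde z_\ep)\le E_\ep(z_\ep)+[D^+_{\ep,c}]_t^s+\ep .
\]
Pass to a subsequence realizing the lower limit in \eqref{l+}. By (A1), we may assume that $\tilde z_\ep\to\one_{\tilde Z}$.

Since $\tilde z_\ep\le u^c_\ep(t)\to\one_B$, we have $\tilde Z\subset B$. By \eqref{sep} and (A2), $u^c_\ep\to1$ uniformly on $[t,s]\times\bar A$. As $A\subset Z$, this gives $A\subset\tilde Z$. Therefore
\[
\M(A,B)\le P(\tilde Z)\le P(Z)+\liminf_\ep\,[D^+_{\ep,c}]_t^s ,
\]
and minimizing over $Z$ proves \eqref{l+}.

For \eqref{l-}, start from $B'\subset Z\subset C$. Lemma~\ref{lem:recovery}, with the level $c$ and a good level in $(c+2\delta,c+3\delta)$, gives a recovery sequence above $u^c_\ep(s)$. Apply \eqref{drag-}. The resulting limit set contains $B$, and it is contained in $C$ by \eqref{sep}.

\emph{Step 2: Adding the two bounds.} By \eqref{subM} for $A\subset B'\subset C$, and by \eqref{defR},
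\begin{equation}\label{sumell}
\begin{split}
\ell^+_\tau(c,t)+\ell^-_\tau(c,t)&\ge\M(A,B)+\M(B,C)-\M(A,C)-P(B')\\
&=p(c,t)-p(c,t+\tau)-R_\delta(c,t).
\end{split}
\end{equation}

\emph{Step 3: Integration in time.} Fix $c\in I$ such that Lemma~\ref{lem:defect} holds and $(c,t)$ is good for almost every $t$. By Fubini's theorem, almost every $c$ qualifies. Let $\tau=\tau_n$ with $n$ large, so that Step 1 applies for almost every $t$.

For a nonnegative nondecreasing function $D$, we have $\int_0^T[D]_t^{t+\tau}dt\le\tau D(T+\tau)$. By Fatou's lemma and \eqref{l+}--\eqref{l-},
\[
\liminf_\ep D^\pm_{\ep,c}(T+\tau)\ge\frac1\tau\int_0^T\ell^\pm_\tau(c,t)\,dt .
\]
The right-hand side does not depend on the family, so it is a lower bound for $\D^\pm_c(T+\tau)$. Adding the two bounds and using \eqref{sumell},
\[
(\D^+_c+\D^-_c)(T+\tau_n)\ge\frac1{\tau_n}\int_0^{\tau_n}p(c,t)\,dt-\frac1{\tau_n}\int_T^{T+\tau_n}p(c,t)\,dt-\frac1{\tau_n}\int_0^TR_{\delta_n}(c,t)\,dt .
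\]
Since $|\{\phi_0=c\}|=0$, we have $\Omega_c(t)\to\Omega_c(0)$ in $L^1$ as $t\to0$. The first term thus has lower limit at least $p(c,0)$. The last term tends to $0$ by Lemma~\ref{lem:defect}.

Let $T$ be a Lebesgue point of $p(c,\cdot)$ and a continuity point of $\D^\pm_c$, with $(c,T)$ good. Almost every $T$ qualifies, and letting $n\to\infty$ gives
\[
\D^+_c(T)+\D^-_c(T)\ge p(c,0)-p(c,T).
\]
On the other hand, for every family, \eqref{balance} and \eqref{liminf} give
\[
\limsup_\ep\big(D^+_{\ep,c}(T)+D^-_{\ep,c}(T)\big)\le p(c,0)-p(c,T).
\]
Since $\liminf D^\pm_{\ep,c}(T)\ge\D^\pm_c(T)$ by \eqref{defD}, both terms converge to the stated limits.
\end{proof}

\subsection{Conclusion: proof of the criterion}\label{sec:concl}
Let $S_I$ be the set of $c\in I$ such that either $\{\phi=c\}$ has positive measure in space-time, or one of the functions
\[
c'\longmapsto\int_0^T\D^\pm_{c'}(t)\,dt,\qquad T\in\mathbb N,
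\]
is discontinuous at $c$. By \eqref{monoD}, $S_I$ is countable.

Fix $c\in I\setminus S_I$. Choose $a_n\uparrow c$ and $b_n\downarrow c$, different from $c$, among the levels covered by Proposition~\ref{prop:dissip}. By \eqref{monoD} and monotone convergence, for almost every $s$,
\begin{equation}\label{contD}
\D^-_{a_n}(s)\to\D^-_c(s),\qquad\D^+_{b_n}(s)\to\D^+_c(s).
\end{equation}
Let $t>0$. Take $s>t$ such that \eqref{contD} holds and Proposition~\ref{prop:dissip} applies to all the pairs $(a_n,s)$ and $(b_n,s)$. Almost every $s>t$ qualifies.

Consider any admissible family. By (A3) with $Z=\Omega_c(t)$, we have $\limsup_\ep M_\ep^{a_n,b_n}(t)\le p(c,t)$. We insert this in \eqref{star} and bound the dissipations at time $t$ by those at time $s$. Letting $\ep\to0$,
\[
p(c,0)-K(b_n-a_n)\le p(c,t)+\D^-_{a_n}(s)+\D^+_{b_n}(s).
\]
Let $n\to\infty$, then $s\downarrow t$. If $\D^+_c$ and $\D^-_c$ are continuous at $t$, which excludes only countably many times, we obtain
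\begin{equation}\label{final}
p(c,0)-p(c,t)\le\D^+_c(t)+\D^-_c(t).
\end{equation}
With \eqref{balance} and \eqref{defD}, this gives
\[
\limsup_\ep E^c_\ep(t)\le p(c,0)-\D^+_c(t)-\D^-_c(t)\le p(c,t),
\]
which is (i).

For almost every $t$ we also have $|\{\phi(t)=c\}|=0$. Then \eqref{liminf} gives the convergence of $u^c_\ep(t)$ and of its energy. The sum $D^+_{\ep,c}(t)+D^-_{\ep,c}(t)$ therefore tends to $p(c,0)-p(c,t)$, and \eqref{defD} and \eqref{final} force $D^\pm_{\ep,c}(t)\to\D^\pm_c(t)$. This proves Theorem~\ref{thm:crit}.\qed

\subsection{Application to the Allen--Cahn equation}\label{sec:AC}
Let $S$ be the union of the sets $S_I$ over a countable family of intervals $I$ covering the regular values below $\phi_\infty$. Let $u_\ep$ satisfy (H1)--(H2) at a level $c_0\in I\setminus S$. We embed $u_\ep$, along an arbitrary sequence $\ep\to0$, in an admissible family. We take $\X_\ep=H^1(\R^d;[0,1])$ and the energy \eqref{energy}. Then (A1) is Proposition~\ref{prop:facts}\ref{f:MM}.

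\subsubsection*{Step 1: The family}
Let $q^c_\ep=q_\ep(\sd_{\Omega_c(0)})$, which is nondecreasing in $c$. Let $u^c_\ep$ solve \eqref{AC} with initial datum
\[
u_\ep(0)\wedge q^c_\ep\quad\text{if }c<c_0,\qquad u_\ep(0)\quad\text{if }c=c_0,\qquad u_\ep(0)\vee q^c_\ep\quad\text{if }c>c_0 .
\]
These data are nondecreasing in $c$ and satisfy (H1) at level $c$. For $c>c_0$, we have $u_\ep(0)\wedge q^c_\ep\to\one_{\Omega_{c_0}(0)}$. By \eqref{sub} and (A1),
\[
\limsup_\ep E_\ep\big(u_\ep(0)\vee q^c_\ep\big)\le p(c_0,0)+p(c,0)-p(c_0,0)=p(c,0).
\]
So (H2) holds at level $c$, and the case $c<c_0$ is symmetric. Proposition~\ref{prop:facts}\ref{f:ESS} now gives (A2).

By standard semilinear parabolic theory, each solution belongs to $C([0,\infty);H^1)\cap C^1((0,\infty);L^2)$ and satisfies \eqref{EDE} in $H=L^2(\ep\,dx)$. Since $W''\ge-18$, it satisfies \eqref{subdiff} with $\Lambda=9\ep^{-2}$. The energy is lower semicontinuous in $L^2$. Proposition~\ref{prop:mono} therefore provides (A4), with the splittings
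\[
D^\pm_{\ep,c}(t)=\int_0^t\int_{\R^d}\ep(\partial_tu^c_\ep)_\pm^2 .
\]

\subsubsection*{Step 2: No energy away from the level set}
We claim that for $c\in I$, $t>0$ and $\eta>0$,
\begin{equation}\label{away}
\int_{\{|\phi(t)-c|\ge\eta\}}e_\ep(u^c_\ep(t))\,dx\longrightarrow0 .
\end{equation}
Write $u=u^c_\ep$. Suppose that the cylinder $[t_0-r^2,t_0]\times\bar B_r(x_0)$ lies in $\{t>0,\ \phi>c\}$. For small $\ep$ we have $u\le\frac14$ there, so that $W'(u)\ge u$ and $\partial_tu-\Delta u+\ep^{-2}u\le0$. The function
\[
r^{-2}\big((2d+1)\ep^2+|x-x_0|^2+t_0-t\big)
\]
is a supersolution, and is at least $1$ on the parabolic boundary. Hence $u=O(\ep^2)$ locally uniformly in $\{t>0,\ \phi>c\}$.

It follows that $\partial_tu-\Delta u$ is locally bounded in that region, uniformly in $\ep$. By interior estimates for the heat equation, so is $\nabla u$. Thus $e_\ep(u)=O(\ep)$ locally uniformly. The same argument applies to $1-u$ in $\{t>0,\ \phi<c\}$.

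It remains to control the energy at infinity. Let $\zeta$ be smooth, with values in $[0,1]$, equal to $0$ on $B_R$ and to $1$ outside $B_{2R}$. Then
\[
\frac d{dt}\int\zeta^2e_\ep(u)=-\int\ep\zeta^2(\partial_tu)^2-2\int\ep\zeta\,\partial_tu\,\nabla\zeta\cdot\nabla u\le\int\ep|\nabla\zeta|^2|\nabla u|^2 .
\]
The right-hand side is uniformly bounded. It tends to $0$ at each positive time, because $\nabla\zeta$ is supported in a compact set where $\phi=\phi_\infty>c$. At time $0$, $\int\zeta^2e_\ep(u)\to0$ by (H2) and Proposition~\ref{prop:facts}\ref{f:MM} with $U=B_R$. Hence $\int\zeta^2e_\ep(u(t))\to0$, and \eqref{away} follows.

\subsubsection*{Step 3: Recovery between obstacles}
Let $t$, $a<a'<b'<b$ and $Z$ be as in (A3). Fix $a''\in(a,a')$ and $b''\in(b',b)$. By Proposition~\ref{prop:facts}\ref{f:per}--\ref{f:MM} and a diagonal argument, there are $y_\ep\in\X_\ep$ with $y_\ep\to\one_Z$ and $E_\ep(y_\ep)\to P(Z)$, such that for small $\ep$,
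\[
y_\ep=1\ \text{ on }\{\phi(t)\le a''\},\qquad y_\ep=0\ \text{ on }\{\phi(t)\ge b''\}.
\]
Set $z_\ep=(y_\ep\vee u^a_\ep(t))\wedge u^b_\ep(t)$. Where $z_\ep\ne y_\ep$, either $z_\ep=u^a_\ep(t)$ and $\phi(t)>a''$, or $z_\ep=u^b_\ep(t)$ and $\phi(t)<b''$. So $z_\ep\to\one_Z$ by (A2), and
\[
E_\ep(z_\ep)\le E_\ep(y_\ep)+\int_{\{\phi(t)\ge a''\}}e_\ep(u^a_\ep(t))+\int_{\{\phi(t)\le b''\}}e_\ep(u^b_\ep(t))=P(Z)+o(1)
\]
by \eqref{away}. This is (A3).

\subsubsection*{Step 4: End of the proof}
The family is admissible, so Theorem~\ref{thm:crit} applies at the level $c_0$. The exceptional times and the limits do not depend on the sequence, so the convergence holds for the full limit $\ep\to0$. The narrow convergence in (ii) follows from the convergence of the total energy and the lower bound on open sets in Proposition~\ref{prop:facts}\ref{f:MM}. Finally, \eqref{LS} follows by dominated convergence. This proves Theorem~\ref{thm:main}.\qed

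\begin{proof}[Proof of Corollary~\ref{coro:star}]
Let $\Omega$ be strictly star-shaped about the origin. The dilates $\lambda\Omega$, $\frac12<\lambda<2$, are regular sublevel sets of a suitable $\phi_0$, obtained by truncating the gauge of $\Omega$. Theorem~\ref{thm:main} applies to at least one of them. Its hypotheses and conclusions are invariant under the scaling $(x,t,\ep)\mapsto(\lambda x,\lambda^2t,\lambda\ep)$, so they transfer to $\Omega$.
\end{proof}

\section{Extension to time-discrete schemes}\label{sec:discrete}
\subsection{The schemes and the result}
In this section $\ep$ is a time step. Both schemes start from $\Omega^0=\Omega_c(0)$.

In the \emph{minimizing movement scheme} \cite{ATW,LS}, $\Omega^{k+1}$ is any minimizer, among bounded sets, of
\[
P(Z)+\frac1\ep\int_{Z\triangle\Omega^k}\dist(x,\partial\Omega^k)\,dx .
\]
It is identified with its set of points of density one, and it is empty if $\Omega^k$ is. The energy is $P_\ep:=P$.

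In the \emph{thresholding scheme} \cite{MBO}, $\Omega^{k+1}=\{G_\ep*\one_{\Omega^k}>\frac12\}$, where $G_\ep$ is the heat kernel at time $\ep$. The energy, introduced in this context in \cite{EO}, is
\[
P_\ep(Z):=\sqrt{\frac\pi\ep}\int_{\R^d\setminus Z}G_\ep*\one_Z\,dx .
\]

\begin{theo}\label{thm:discrete}
Let $S$ be the set of Theorem~\ref{thm:main}, and let $c<\phi_\infty$ be a regular value of $\phi_0$ outside $S$. For either scheme, and for almost every $t>0$,
\[
\Omega^{\lfloor t/\ep\rfloor}\to\Omega_c(t)\ \text{ in }L^1,\qquad P_\ep\big(\Omega^{\lfloor t/\ep\rfloor}\big)\to P(\Omega_c(t)).
\]
In particular, the time-integrated energies converge on every interval $[0,T]$.
\end{theo}

We use the known convergence of both schemes to the level set flow, see \cite{Ch,CMP} for the first and \cite{Ev,BG} for the second. The iterates stay in $B_R$, and for all $\eta,T>0$ and small $\ep$,
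\begin{equation}\label{incl}
\Omega_{c-\eta}(k\ep)\subset\Omega^k\subset\Omega_{c+\eta}(k\ep)\qquad\text{whenever }k\ep\le T .
\end{equation}

We also use two properties of the thresholding energy. First, $P_\ep(Z)\le P(Z)$, which follows from $\int|\one_Z(x+y)-\one_Z(x)|\,dx\le\int_{\partial^*Z}|y\cdot\nu|\,d\mathcal H^{d-1}$. Second, $P_\ep$ satisfies (A1) on subsets of $B_R$. This is proved in \cite{EO} on a torus. It carries over by placing $B_R$ in a large torus, since periodizing the kernel decreases the energy.

\subsection{The monotonicity formula revisited}
\begin{lem}\label{lem:discrete}
Let $u(t)=u_k\in\X$ for $k\ep\le t<(k+1)\ep$. Suppose that there are $d_k^\pm\ge0$ with $d_k^++d_k^-=E(u_k)-E(u_{k+1})$ such that, for all $z\in\X$,
\begin{equation}\label{step}
\begin{split}
z\le u_{k+1}&\ \Longrightarrow\ E(z\wedge u_k)\le E(z)+d_k^+,\\
z\ge u_{k+1}&\ \Longrightarrow\ E(z\vee u_k)\le E(z)+d_k^-.
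\end{split}
\end{equation}
Then $D^\pm_u(t)=\sum_{k<\lfloor t/\ep\rfloor}d^\pm_k$ is a splitting. If $v$ is a second such curve, with $u_k\le v_k$ and $u_{k+1}\le v_k$ for all $k\le s/\ep$, then \eqref{key} holds for $0\le t<s$.
\end{lem}
\begin{proof}
Repeat Step 3 of the proof of Proposition~\ref{prop:mono}, with the partition given by the jump times. In \eqref{recur}, the assumption $u_{k+1}\le v_k$ gives $y_k\ge u_{k+1}$, so that \eqref{step} applies to both operations.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:discrete}}
We run the scheme from $\Omega_c(0)$ for every $c\in I$, and check that this gives an admissible family.

\subsubsection*{Minimizing movements}
Let $\X_\ep$ consist of the indicator functions of subsets of $B_R$ of finite perimeter, with energy $P$, and let $u_k=\one_{\Omega^k}$. Write $A=\Omega^k$ and $B=\Omega^{k+1}$. By the minimality of $B$,
\begin{equation}\label{minB}
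P(B)\le P(Y)\qquad\text{whenever }Y\triangle A\subset B\triangle A .
\end{equation}
In particular, the numbers
\[
d^+=P(A\cap B)-P(B),\qquad d^-=P(A\cup B)-P(B)
\]
are nonnegative. By submodularity, $d^++d^-\le P(A)-P(B)$.

If $Z\subset B$, then $Y=Z\cup(A\cap B)$ is allowed in \eqref{minB}. Submodularity for the pair $Z$, $A\cap B$ gives
\[
P(Z\cap A)\le P(Z)+P(A\cap B)-P(Y)\le P(Z)+d^+ .
\]
If $Z\supset B$, the set $Y=Z\cap(A\cup B)$ gives in the same way $P(Z\cup A)\le P(Z)+d^-$. We increase $d^+$ until $d^++d^-=P(A)-P(B)$, and Lemma~\ref{lem:discrete} applies.

Now (A1) is Proposition~\ref{prop:facts}\ref{f:per}. The inclusions \eqref{incl} give (A2), and also (A3) with $z_\ep=\one_Z$. Together with the Lipschitz bound on $\phi$, they give the ordering required in Lemma~\ref{lem:discrete} for fixed levels $a<b$ and small $\ep$. Hence (A4) holds, and Theorem~\ref{thm:crit} gives the result.

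\subsubsection*{Thresholding}
Here we keep track of two consecutive iterates, as in the theory of threshold networks \cite{GFP}. Let $\X_\ep$ be the set of pairs $(f,g)$ of indicator functions of subsets of $B_R$, and let
\[
E_\ep(f,g)=\frac12\sqrt{\frac\pi\ep}\iint G_\ep(x-y)\,|f(x)-g(y)|\,dx\,dy .
\]
This energy is submodular, since $(r,r')\mapsto|r-r'|$ is. Identifying sets with their indicator functions and expanding,
\begin{equation}\label{twostep}
E_\ep(f,g)=\frac12\big(P_\ep(f)+P_\ep(g)\big)+\frac12\sqrt{\frac\pi\ep}\,\big\|G_{\ep/2}*(f-g)\big\|_{L^2}^2 .
\end{equation}
For a sequence of bounded energy, both components are thus relatively compact and have the same limit points, and (A1) follows.

Set $\Omega^{-1}=\Omega^0$. Let $u_k$ be the pair formed by $\one_{\Omega^k}$ and $\one_{\Omega^{k-1}}$, with the iterate of even index in first position. From $u_k$ to $u_{k+1}$, one component stays equal to $g=\one_{\Omega^k}$. The other changes from $f=\one_{\Omega^{k-1}}$ to $f'=\one_{\Omega^{k+1}}$. By symmetry, we may write $u_k=(f,g)$ and $u_{k+1}=(f',g)$. For every indicator function $h$,
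\begin{equation}\label{affine}
E_\ep(f,g)-E_\ep(h,g)=\int(h-f)\,\omega,\qquad\omega:=\frac12\sqrt{\frac\pi\ep}\,(2G_\ep*g-1),
\end{equation}
and $f'=\one_{\{\omega>0\}}$. So the numbers
\[
d^+=\int_{\{f'>f\}}\omega,\qquad d^-=-\int_{\{f'<f\}}\omega
\]
are nonnegative, and their sum is $E_\ep(u_k)-E_\ep(u_{k+1})$.

If $z=(z_1,z_2)\le u_{k+1}$, then $z\vee u_k=(z_1\vee f,g)$. By submodularity and \eqref{affine},
\[
E_\ep(z\wedge u_k)-E_\ep(z)\le E_\ep(u_k)-E_\ep(z\vee u_k)=\int_{\{z_1>f\}}\omega\le d^+ .
\]
The second half of \eqref{step} is symmetric. Properties (A2)--(A4) follow from \eqref{incl} and Lemma~\ref{lem:discrete} as before. In (A3) we take $z_\ep=(\one_Z,\one_Z)$, whose energy is $P_\ep(Z)\le P(Z)$. The same bound and (A1) give the convergence of the initial energies. Theorem~\ref{thm:crit} thus applies to $E_\ep(u_k)$.

It remains to return to $P_\ep$. By \eqref{affine}, $f'$ minimizes $E_\ep(\cdot,g)$. Together with \eqref{twostep}, this gives
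\[
\tfrac12\big(P_\ep(f')+P_\ep(g)\big)\le E_\ep(f',g)\le E_\ep(g,g)=P_\ep(g).
\]
Hence $P_\ep(\Omega^{k+1})\le E_\ep(u_{k+1})\le P_\ep(\Omega^k)$. The upper bound for $P_\ep(\Omega^{\lfloor t/\ep\rfloor})$ now follows from Theorem~\ref{thm:crit}, and the lower bound from (A1) for $P_\ep$.

For both schemes the energies are at most $P(\Omega_c(0))$, so the time integrals converge by dominated convergence.\qed

\begin{thebibliography}{CCMS}
\bibitem[ATW]{ATW} F. Almgren, J. E. Taylor, L. Wang, \emph{Curvature-driven flows: a variational approach}, SIAM J. Control Optim. 31 (1993).
\bibitem[At]{At} H. Attouch, \emph{Variational convergence for functions and operators}, Pitman, 1984.
\bibitem[BK]{BK} R. Bamler, B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.
\bibitem[BG]{BG} G. Barles, C. Georgelin, \emph{A simple proof of convergence for an approximation scheme for computing motions by mean curvature}, SIAM J. Numer. Anal. 32 (1995).
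\bibitem[BSS]{BSS} G. Barles, H. M. Soner, P. E. Souganidis, \emph{Front propagation and phase field theory}, SIAM J. Control Optim. 31 (1993).
\bibitem[BS]{BS} G. Barles, P. E. Souganidis, \emph{A new approach to front propagation problems: theory and applications}, Arch. Rational Mech. Anal. 141 (1998).
\bibitem[BrS]{BrS} L. Bronsard, B. Stoth, \emph{On the existence of high multiplicity interfaces}, Math. Res. Lett. 3 (1996).
\bibitem[Ch]{Ch} A. Chambolle, \emph{An algorithm for mean curvature motion}, Interfaces Free Bound. 6 (2004).
\bibitem[CMP]{CMP} A. Chambolle, M. Morini, M. Ponsiglione, \emph{Nonlocal curvature flows}, Arch. Ration. Mech. Anal. 218 (2015).
\bibitem[CGG]{CGG} Y.-G. Chen, Y. Giga, S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. 33 (1991).
\bibitem[CCMS]{CCMS} O. Chodosh, K. Choi, C. Mantoulidis, F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. 237 (2024).
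\bibitem[DL]{DL} G. De Philippis, T. Laux, \emph{Implicit time discretization for the mean curvature flow of mean convex sets}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 21 (2020).
\bibitem[EO]{EO} S. Esedo\u glu, F. Otto, \emph{Threshold dynamics for networks with arbitrary surface tensions}, Comm. Pure Appl. Math. 68 (2015).
\bibitem[Ev]{Ev} L. C. Evans, \emph{Convergence of an algorithm for mean curvature motion}, Indiana Univ. Math. J. 42 (1993).
\bibitem[ESS]{ESS} L. C. Evans, H. M. Soner, P. E. Souganidis, \emph{Phase transitions and generalized motion by mean curvature}, Comm. Pure Appl. Math. 45 (1992).
\bibitem[ES1]{ES1} L. C. Evans, J. Spruck, \emph{Motion of level sets by mean curvature I}, J. Differential Geom. 33 (1991).
\bibitem[ES4]{ES4} L. C. Evans, J. Spruck, \emph{Motion of level sets by mean curvature IV}, J. Geom. Anal. 5 (1995).
\bibitem[FLS]{FLS} J. Fischer, T. Laux, T. M. Simon, \emph{Convergence rates of the Allen--Cahn equation to mean curvature flow: a short proof based on relative entropies}, SIAM J. Math. Anal. 52 (2020).
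\bibitem[FL]{FL} J. Fuchs, T. Laux, \emph{Strong convergence of the thresholding scheme for the mean curvature flow of mean convex sets}, Adv. Calc. Var. 17 (2024).
\bibitem[GM]{GM} N. Gigli, S. Mosconi, \emph{The abstract Lewy--Stampacchia inequality and applications}, J. Math. Pures Appl. 104 (2015).
\bibitem[GFP]{GFP} E. Goles-Chacc, F. Fogelman-Souli\'e, D. Pellegrin, \emph{Decreasing energy functions as a tool for studying threshold networks}, Discrete Appl. Math. 12 (1985).
\bibitem[Il]{Il} T. Ilmanen, \emph{Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature}, J. Differential Geom. 38 (1993).
\bibitem[IW]{IW} T. Ilmanen, B. White, \emph{Fattening in mean curvature flow}, Ars Inven. Anal. (2025).
\bibitem[LO]{LO} T. Laux, F. Otto, \emph{Convergence of the thresholding scheme for multi-phase mean-curvature flow}, Calc. Var. Partial Differential Equations 55 (2016).
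\bibitem[LSi]{LSi} T. Laux, T. M. Simon, \emph{Convergence of the Allen--Cahn equation to multiphase mean curvature flow}, Comm. Pure Appl. Math. 71 (2018).
\bibitem[LS]{LS} S. Luckhaus, T. Sturzenhecker, \emph{Implicit time discretization for the mean curvature flow equation}, Calc. Var. Partial Differential Equations 3 (1995).
\bibitem[Mag]{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.
\bibitem[MS]{MS} C. McSwiggen, S. Serfaty, \emph{Hydrodynamics for hypersingular interactions by $\Gamma$-convergence of gradient flows}, arXiv:2610.34136.
\bibitem[MBO]{MBO} B. Merriman, J. K. Bence, S. J. Osher, \emph{Motion of multiple junctions: a level set approach}, J. Comput. Phys. 112 (1994).
\bibitem[MeS]{MeS} J. Metzger, F. Schulze, \emph{No mass drop for mean curvature flow of mean convex hypersurfaces}, Duke Math. J. 142 (2008).
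\bibitem[Mod]{Mod} L. Modica, \emph{The gradient theory of phase transitions and the minimal interface criterion}, Arch. Rational Mech. Anal. 98 (1987).
\bibitem[SS]{SS} E. Sandier, S. Serfaty, \emph{Gamma-convergence of gradient flows with applications to Ginzburg--Landau}, Comm. Pure Appl. Math. 57 (2004).
\bibitem[Ser]{Ser} S. Serfaty, \emph{Gamma-convergence of gradient flows on Hilbert and metric spaces and applications}, Discrete Contin. Dyn. Syst. 31 (2011).
\bibitem[To]{To} Y. Tonegawa, \emph{Integrality of varifolds in the singular limit of reaction-diffusion equations}, Hiroshima Math. J. 33 (2003).
\bibitem[UL]{UL} A. Ullrich, T. Laux, \emph{Generic level sets in mean curvature flow are BV solutions}, J. Geom. Anal. 34 (2024).
\bibitem[Wh]{Wh} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).
\end{thebibliography}

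\end{document}
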